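\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\dhor}{\mathsf{D}_{\mathsf{hor}}}
\newcommand{\dver}{\mathsf{D}_{\mathsf{ver}}}
\newcommand{\ent}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\e}{\operatorname{e}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\title{Fewer Operations and Better Bounds\\ in the Bilinear Bogolyubov Argument}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ and $H$ be finite abelian groups and let $A\subseteq G\times H$ have density $\delta$. Mili\'cevi\'c showed that seven directional difference operations turn $A$ into a set containing a bilinear Bohr variety of codimension $\log^{O(1)}\delta^{-1}$. We show that four operations suffice, with exponent $8+\eps$. Four is best possible, and we determine exactly which sequences of operations work. With $O(\log\eps^{-1})$ operations we lower the exponent to $2+\eps$, and the number of bilinear conditions to the nearly optimal $\log^{1+\eps}\delta^{-1}$. The main new tool is a nearly optimal linear Bogolyubov lemma: if $A\subseteq G$ has density $\delta$, then $mA-mA$ contains a Bohr set of codimension $O_\eps(\log^{1+\eps}\delta^{-1})$, where $m$ depends only on $\eps$.
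\end{abstract}

\section{Introduction}

Bogolyubov's lemma says that if $A$ is a dense subset of a finite abelian group, then $2A-2A$ contains a large Bohr set. Its bilinear analogue concerns dense sets $A\subseteq G\times H$ and the two operations
\[\dhor A=\{(x_1-x_2,y): (x_1,y),(x_2,y)\in A\},\qquad \dver A=\{(x,y_1-y_2): (x,y_1),(x,y_2)\in A\}.\]
We call a composition of these operations a \emph{word}.

Some definitions are needed to describe the structure that appears. Let $\hat G$ be the group of homomorphisms $G\to\mathbb T=\mathbb R/\mathbb Z$, and let $\|\cdot\|$ be the distance to $0$ in $\mathbb T$. For a set or tuple $\Gamma$ of characters, the \emph{Bohr set} $B(\Gamma;\rho)$ of codimension $|\Gamma|$ and radius $\rho$ consists of all $x$ with $\|\gamma(x)\|\le\rho$ for every $\gamma\in\Gamma$. A map $L$ is \emph{Freiman-linear} if $L(a-b)=L(a)-L(b)$ whenever $a$, $b$ and $a-b$ lie in its domain. A \emph{bilinear Bohr variety} is a set
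\begin{equation}\label{variety}
W=\big\{(x,y)\in B(\Gamma;\rho)\times B(\Psi;\rho): x\in B(L_1(y),\dots,L_r(y);\rho)\big\},
\end{equation}
where $\Gamma\subseteq\hat G$, $\Psi\subseteq\hat H$ and $L_1,\dots,L_r\colon B(\Psi;\rho)\to\hat G$ are Freiman-linear. Throughout, $\delta$ is the density of $A$ and
\[\ell=\log\delta^{-1}+2.\]

For vector spaces over finite fields, Bienvenu and L\^e~\cite{BL} and Gowers and Mili\'cevi\'c~\cite{GM} found such a variety after six operations. Hosseini and Lovett~\cite{HL} obtained codimension $\ell^{64+o(1)}$ using nine. Polcyn, Reiher and Schoen~\cite{PRS} recently lowered this to $O(\ell^8)$ by inserting a new linear lemma into the proof of Hosseini and Lovett. For arbitrary finite abelian groups, Mili\'cevi\'c~\cite{Mil} proved that $\dhor\dver\dver\dhor\dver\dhor\dhor A$ contains a variety with $r,|\Gamma|,|\Psi|\le\ell^{O(1)}$ and $\rho\ge\exp(-\ell^{O(1)})$, with an unspecified exponent.

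Our first theorem finds the structure after only two operations, up to translation.

\begin{theorem}[Four operations]\label{four}
Let $\eps\in(0,1]$ and $n\ge4$. Let $G,H$ be finite abelian groups and let $A\subseteq G\times H$ have density $\delta>0$. There is a bilinear Bohr variety $W$ with
\[r=O(\ell^{2+\eps}),\qquad|\Gamma|=O(\ell^{4+\eps}),\qquad|\Psi|=O(\ell^{8+\eps}),\qquad\rho\ge\ell^{-O(1)},\]
such that $\dver\dhor A$ contains a translate of every subset of $W$ of size at most $n$. In particular,
\[W\subseteq\dver\dhor\dver\dhor A\qquad\text{and}\qquad W\subseteq\dhor\dver\dver\dhor A.\]
The implied constants depend only on $\eps$ and $n$.
\end{theorem}

To get the last assertion, translate the rectangle $\{0,x\}\times\{0,y\}$, which lies in $W$ whenever $(x,y)$ does. As far as we know, the sufficiency of four operations is new even for vector spaces and without bounds. It leads to a complete classification.

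\begin{corollary}\label{words}
Let $w$ be a word that uses each operation at least twice and is not of the form $\dver^a\dhor^b$ or $\dhor^a\dver^b$. Then $wA$ always contains a bilinear Bohr variety with $r,|\Gamma|,|\Psi|,\rho^{-1}\le\ell^{O(1)}$. For every other word, $r+|\Gamma|+|\Psi|$ cannot be bounded by any function of $\delta$.
\end{corollary}

Longer words give much smaller exponents.

\begin{theorem}[Nearly quadratic bounds]\label{long}
For every $\eps\in(0,1]$ there is $b=O(\log(2/\eps))$ with the following property. If $G,H$ are finite abelian groups and $A\subseteq G\times H$ has density $\delta>0$, then $\dhor\dver^b\dhor\dver^2\dhor^bA$ contains a bilinear Bohr variety with
\[r=O_\eps(\ell^{1+\eps}),\qquad|\Gamma|=O_\eps(\ell^{1+\eps}),\qquad|\Psi|=O_\eps(\ell^{2+\eps}),\qquad\rho\ge\ell^{-O_\eps(1)}.\]
\end{theorem}

Any bound for the bilinear problem contains one for the linear problem, as products $A\times H$ show. The known linear results are too weak for Theorem~\ref{long}, so we prove a new one.

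\begin{theorem}[Linear Bogolyubov lemma]\label{linear}
For every $\eps\in(0,1]$ there is $m=O(\eps^{-3})$ with the following property. If $A$ has density at least $\delta>0$ in a finite abelian group, then $mA-mA$ contains a Bohr set $B(\Gamma;1/(6D))$ with $|\Gamma|\le D$, where $D=O_\eps(\ell^{1+\eps})$ depends only on $\eps$ and $\delta$.
\end{theorem}

Sanders~\cite{San} found a Bohr set of codimension $O(\ell^4)$ in $2A-2A$. Fei~\cite{Fei} and Hosseini, Kelley and Lovett~\cite{HKL} improved this to $O(\ell^3)$. With a bounded number of summands, $O(\ell^2)$ was known under a bounded torsion assumption~\cite{HKL,PRS}. Raghavan~\cite{Rag} reached the exponent $1+\eps$ in the Freiman--Ruzsa theorem, but the Bogolyubov lemmas with linear codimension used there need $O(\ell)$ summands. Theorem~\ref{linear} also gives codimension $O_\eps(\ell^{2+\eps})$ inside $2A-2A$ in every finite abelian group; see the remark after Corollary~\ref{ap}.

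\medskip
\noindent\textbf{Remark on bounds.} The exponents of $r$ and $|\Gamma|$ in Theorem~\ref{long} are optimal up to $\eps$ (Appendix~\ref{app}). The ideal statement would bound all of $r,|\Gamma|,|\Psi|$ by $O(\ell)$ for one fixed word, and we do not prove it. Removing $\eps$ would settle the polynomial Bogolyubov conjecture. Our bound on $|\Psi|$ loses a further factor of about $\ell$, because the maps $L_i$ are selected one at a time in Proposition~\ref{select}.

\medskip
\noindent\textbf{Relation to earlier proofs and an outline.} We keep the three-step plan of~\cite{HL,Mil}.
\begin{itemize}
\item[\textbf{Step 1.}] Put a Bohr set in each dense row.
\item[\textbf{Step 2.}] Show that the frequencies which survive vertical differencing depend linearly on the row.
\item[\textbf{Step 3.}] Pass from a dense set of rows to a Bohr set of rows.
\end{itemize}
In Step 2 we select all the linear maps by counting collisions, before using any structure theorem. For Theorem~\ref{four}, random sampling in the spirit of Croot and Sisask~\cite{CS} saves one operation in Step 1 and two in Step 3. Neither the lattice theory nor the algebraic regularity lemma of~\cite{Mil} is needed.

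The proof of Theorem~\ref{linear} starts from ideas of Polcyn, Reiher and Schoen~\cite{PRS}. They view a Fourier spectrum as a random character and add independent copies of it until the second differences of entropy are small. Their Propositions 2.3 and 4.1 exploit these second differences in groups of bounded torsion. Our Lemma~\ref{key} differs in two ways. Its conclusion has the same form as its hypothesis, so it can be iterated, and it holds in all abelian groups. Conditioning on differences of independent copies is inspired by~\cite{GGMT}. The use of dilates was suggested by the cancellation of first-order errors in~\cite{HKL}.

\medskip
\noindent\textbf{Conventions and organization.} Logarithms are natural and $\e(t)=\exp(2\pi it)$. The row of $S\subseteq G\times H$ indexed by $y$ is $S_{\bullet y}$. From now on $\eps$ is fixed, $m$ is the integer in Theorem~\ref{linear}, and implied constants may depend on $\eps$ and on other parameters declared to be fixed. We write $X\lesssim Y^a$ if $X=O(Y^{a+C\eps})$ with $C$ absolute. It suffices to prove Theorems~\ref{four} and~\ref{long} with such bounds, since $\eps$ can be rescaled.

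Section~\ref{secBohr} treats Bohr sets, Section~\ref{secLin} proves Theorem~\ref{linear}, and Section~\ref{secFre} adapts it to produce Freiman-linear maps. Section~\ref{secSel} carries out Step 2. Theorems~\ref{four} and~\ref{long} are proved in Section~\ref{secMain}, and Corollary~\ref{words} in the appendix.

\section{Bohr sets and dissociated sequences}\label{secBohr}

We use the standard estimates~\cite[Lemma 4.20]{TV}
\begin{equation}\label{size}
|B(\Gamma;\rho)|\ge\rho^{|\Gamma|}|G|,\qquad|B(\Gamma;2\rho)|\le4^{|\Gamma|}|B(\Gamma;\rho)|.
\end{equation}

\begin{lemma}\label{fill}
If $S$ misses fewer than $\frac12(\rho/2)^{|\Gamma|}|G|$ elements of $B(\Gamma;\rho)$, then $S-S\supseteq B(\Gamma;\rho/2)$.
\end{lemma}
\begin{proof}
Given $x\in B(\Gamma;\rho/2)$, by~\eqref{size} some $x'\in B(\Gamma;\rho/2)$ has both $x'$ and $x'+x$ in $S$.
\end{proof}

A sequence in an abelian group is \emph{dissociated} if its subset sums are distinct. Its \emph{span} is the set of its combinations with coefficients in $\{-1,0,1\}$. Appending an element outside the span preserves dissociativity. A dissociated sequence of length $k$ in the integer box $[-R,R]^N$ satisfies $2^k\le(2kR+1)^N$, so
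\begin{equation}\label{diss}
k=O(N\log(2NR)).
\end{equation}

The next lemma says that a random Bohr set imposes only those conditions that are concentrated. The \emph{collision probability} of a random variable is the probability that two independent copies of it agree.

\begin{lemma}\label{cover}
Let $N\ge1$ and $0<\rho\le1/2$, and put $R=\lceil(N/\rho)^4\rceil$ and $q=(2R+1)^N$. Let $\gamma$ be a random element of $\hat G^N$ and let $E\subseteq\hat G$. Suppose that for each non-zero $\mu\in[-R,R]^N$ the character $\mu\cdot\gamma=\sum_i\mu_i\gamma_i$ either always lies in $E$ or has collision probability at most $\tau$. Then all but at most $4q^2\tau|G|$ elements of $B(E;1/4)$ lie in $B(\gamma;\rho)$ for some possible value of $\gamma$.
\end{lemma}
\begin{proof}
The function $\Phi(\theta)=\prod_{i}\cos^{2R}(\pi\theta_i)-\cos^{2R}(\pi\rho)$ on $\mathbb T^N$ is positive only if $\|\theta_i\|<\rho$ for all $i$. Its Fourier coefficients $c_\mu$ are supported on $[-R,R]^N$. Those with $\mu\ne0$ are non-negative and have sum at most $1$, while
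\[c_0\ge q^{-1}-\exp(-\pi^2\rho^2R)\ge1/(2q).\]
Consider $\E_\gamma\Phi(\gamma(x))=\sum_\mu c_\mu\E_\gamma\e((\mu\cdot\gamma)(x))$. Terms of the first kind have non-negative real part on $B(E;1/4)$. The mean square over $x\in G$ of $\E_\gamma\e((\mu\cdot\gamma)(x))$ is the collision probability of $\mu\cdot\gamma$. So the terms of the second kind add up to a function of $L^2$ norm at most $\sqrt\tau$, which has modulus at least $1/(2q)$ at no more than $4q^2\tau|G|$ points. At every other point of $B(E;1/4)$ we have $\E_\gamma\Phi(\gamma(x))>0$.
\end{proof}

\section{Entropy and the linear Bogolyubov lemma}\label{secLin}

Write $\ent$ for Shannon entropy. For independent random variables $Q$ and $\xi$ in a finite abelian group and an integer $c$, let
\[\Delta_Q(c)=\ent(Q+c\xi)-\ent(Q)\ge0.\]
By the Kaimanovich--Vershik inequality~\cite{KV}, adding an independent variable to $Q$ cannot increase $\Delta_Q(c)$. Let $\xi_1,\dots,\xi_5$ be independent copies of $\xi$, independent of $Q$. For $t\in\mathbb Z^5$ it follows that
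\[\operatorname{def}(t)=\sum_i\Delta_Q(t_i)-\Big(\ent\Big(Q+\sum_it_i\xi_i\Big)-\ent(Q)\Big)\]
is non-negative, and likewise for sums over fewer indices. Put
\[\Sigma=(\xi_2-\xi_1,\dots,\xi_5-\xi_1),\qquad a_j=2^j-1,\qquad t^{(j)}=(a_{j+1},-2a_j,-2a_j,a_j,a_j).\]
The entries of $t^{(j)}$ sum to $1$, and so does its first entry together with either the second or the third.

\begin{lemma}\label{key}
Let $c\in\mathbb Z$, $J\ge1$ and $\eta\ge0$. If $\operatorname{def}(ct^{(j)})\le\eta$ for $1\le j<J$, then
\[\ent(Q+c\xi_1\mid\Sigma)-\ent(Q)\le\frac{\Delta_Q(ca_J)}{a_J}+\frac\eta2.\]
\end{lemma}
\begin{proof}
Denote the left-hand side by $g$. Let $(\xi_i')$ be a conditionally independent copy of $(\xi_i)$ given $\Sigma$, with $Q$ independent of both. Then $\xi_i'-\xi_i$ does not depend on $i$. Put $u=Q+c(\xi_i'-\xi_i)$. For $t\in\mathbb Z^5$ and $U\subseteq[5]$ define
\[\theta_t(U)=\ent\Big(u+c\sum_{i\in U}t_i\xi_i\;\Big|\;(\xi_i)_{i\notin U}\Big)-\ent(Q)-\sum_{i\in U}\Delta_Q(ct_i).\]
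We record four properties.
\begin{itemize}
\item[\textbf{(a)}] $\theta_t$ is submodular. Indeed, with $S=u+c\sum_{i\le5}t_i\xi_i$, its first term equals $\ent(S,(\xi_i)_{i\notin U})-\sum_{i\notin U}\ent(\xi_i)$, because the $\xi_i$ are independent.
\item[\textbf{(b)}] $\theta_t(\emptyset)=\ent(Q+c\xi_1'\mid\xi_1,\dots,\xi_5)-\ent(Q)=g$.
\item[\textbf{(c)}] If $\sum_{i\in U}t_i=1$, then $u+c\sum_{U}t_i\xi_i=Q+c\sum_Ut_i\xi_i'$. Dropping the conditioning gives $\theta_t(U)\le0$. If moreover $U=[5]$, then $\theta_t(U)=-\operatorname{def}(ct)$.
\item[\textbf{(d)}] By symmetry, $\theta_t(\{i\})=\phi(t_i)$ for a single function $\phi$. By (c), $\phi(1)\le0$. Conditioning also on $\xi_i$ gives $\phi(a)\ge g-\Delta_Q(ca)$ for all $a$.
\end{itemize}
Take $t=t^{(j)}$. By (a) and (b),
\begin{align*}
\theta_t(\{1\})+\theta_t([5])&\le\theta_t(\{1,2\})+\theta_t(\{1,3,4,5\})\\
&\le\theta_t(\{1,2\})+\theta_t(\{1,3\})+\theta_t(\{4\})+\theta_t(\{5\})-2g.
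\end{align*}
By (c) and (d), this gives $\phi(a_{j+1})\le2\phi(a_j)-2g+\eta$. Starting from $\phi(a_1)\le0$, we obtain $\phi(a_J)\le(2^{J-1}-1)(\eta-2g)$. Comparing with $\phi(a_J)\ge g-\Delta_Q(ca_J)$ yields $a_Jg\le\Delta_Q(ca_J)+(2^{J-1}-1)\eta$.
\end{proof}

We say that a set $S\subseteq G$ \emph{carries} a random character $\xi\in\hat G$ if there is a non-zero function $\psi\colon G\to\mathbb C$, supported on $S$, such that $\Prob(\xi=\lambda)$ is proportional to $|\hat\psi(\lambda)|^2$. Here $\hat\psi(\lambda)=\E_x\psi(x)\e(-\lambda(x))$.

\begin{lemma}\label{carry}
\textbf{(i)} If $A$ has density at least $\delta$, then $A-A$ carries a random character of entropy at most $2\log\delta^{-1}$.

\textbf{(ii)} If $S$ carries $\xi$, then $S+S+S+S+S$ carries $\xi_1$ conditioned on any possible value of $\Sigma$.
\end{lemma}
\begin{proof}
Part (i) is inequality (2.7) of~\cite{PRS}. Let $\alpha$ be the density of $A$ and take $\psi=1_A*1_{-A}$. Then $\hat\psi\ge0$, $\sum\hat\psi=\alpha$ and $\sum\hat\psi^2\ge\alpha^4$. By Jensen's inequality, $\ent(\xi)\le2\log\sum_\lambda\Prob(\xi=\lambda)^{1/2}\le2\log\alpha^{-1}$.

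For (ii), let the value be $(\sigma_2,\dots,\sigma_5)$ and put $\sigma_1=0$. The conditional law is proportional to $|\prod_i\hat\psi(\lambda+\sigma_i)|^2$. The product is the Fourier transform of the convolution of the five functions $\psi(x)\e(-\sigma_i(x))$.
\end{proof}

The next lemma uses the Riesz product proof of Chang's theorem~\cite{Chang}.

\begin{lemma}\label{finish}
Suppose that $S$ carries $\xi$, and that $Q\in\hat G$ is independent of $\xi$ with $\Delta_Q(1)\le1/10$. Let $D\ge\max(1,16\ent(Q))$. Then $S-S\supseteq B(\Gamma;1/(6D))$ for some $\Gamma$ with $|\Gamma|\le D$.
\end{lemma}
\begin{proof}
Let $f$ and $F$ be the square roots of the laws of $Q$ and $Q+\xi$. These are unit vectors in $\ell^2(\hat G)$. By Jensen's inequality,
\[\E_\xi\langle f(\cdot-\xi),F\rangle=\E\frac{F(Q+\xi)}{f(Q)}\ge\exp(-\Delta_Q(1)/2).\]
Put $a(\lambda)=\sum_\mu f(\mu)f(\mu+\lambda)\in[0,1]$. By Cauchy--Schwarz,
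\[\E\,a(\xi_1-\xi_2)=\|\E_\xi f(\cdot-\xi)\|_2^2\ge e^{-1/10}\ge0.9.\]
So there is $\xi_0\in\hat G$ such that $a(\xi-\xi_0)\ge1/2$ with probability at least $0.8$. Let $\Gamma$ be a maximal dissociated sequence in $\{a\ge1/2\}$, so that its span contains this set.

The function $P(x)=|G|^{-1}|\sum_\mu f(\mu)\e(\mu(x))|^2$ is a probability distribution on $G$ with $\sum_xP(x)\e(\lambda(x))=a(\lambda)$. The entropic uncertainty principle~\cite{MU} gives $\ent(P)+\ent(Q)\ge\log|G|$. The product $\mathcal R(x)=\prod_{\gamma\in\Gamma}(1+\frac14\cos2\pi\gamma(x))$ has mean $1$, by dissociativity. Using $\log(1+v)\ge v-v^2$ for $|v|\le1/4$, and then Gibbs' inequality, we get
\[\frac{|\Gamma|}{16}\le\sum_xP(x)\log\mathcal R(x)\le\log|G|-\ent(P)\le\ent(Q).\]

Finally, let $x\in B(\Gamma;1/(6D))$. Then $\|(\xi-\xi_0)(x)\|\le1/6$ with probability at least $0.8$, so $|\E\e(\xi(x))|\ge0.4-0.2>0$. This expectation is a multiple of $\sum_v\psi(v+x)\overline{\psi(v)}$, where $\psi$ is supported on $S$. Hence $x\in S-S$.
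\end{proof}

Let $\mathcal C=\{a_j,-2a_j:1\le j\le J\}$, and let $\mathcal C^i$ be the set of products of $i$ elements of $\mathcal C$. Thus $\mathcal C^0=\{1\}$ and $|\mathcal C^i|\le(2J)^i$.

\begin{proposition}\label{round}
Let $i\ge1$, $d>0$ and $1\le M\le a_J$. Suppose that $S$ carries $\xi$ and that $\sum_{c\in\mathcal C^i}\Delta_Q(c)\le d$. Then there are independent $\xi^*$ and $Q^*$ such that the fivefold sumset of $S$ carries $\xi^*$, $\ent(Q^*)\le\ent(Q)+4Md$, and
\[\sum_{c\in\mathcal C^{i-1}}\big(\ent(Q^*+c\xi^*)-\ent(Q^*)\big)\le3(2J)^{i-1}d/M.\]
\end{proposition}
\begin{proof}
Consider the move that adds to $Q$ at most four new independent copies of $\xi$, each multiplied by an element of $\mathcal C^i$. A move increases none of the $\Delta_Q(c)$, and it increases $\ent(Q)$ by at most $4d$. Make moves for as long as one of them lowers $\sum_{c\in\mathcal C^i}\Delta_Q(c)$ by more than $d/M$. This stops after at most $M$ moves. Call the result $Q^*$.

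No further move lowers any $\Delta_{Q^*}(c)$ with $c\in\mathcal C^i$ by more than $d/M$. Adding the terms $t_l\xi_l$ one at a time therefore shows that, relative to $Q^*$, we have $\operatorname{def}(t)\le4d/M$ whenever all entries of $t$ lie in $\mathcal C^i$. For $c\in\mathcal C^{i-1}$, Lemma~\ref{key} now gives
\[\ent(Q^*+c\xi_1\mid\Sigma)-\ent(Q^*)\le3d/M.\]
Sum over $c$, fix a value of $\Sigma$ that does at least as well as the average, and let $\xi^*$ be $\xi_1$ conditioned on that value. Lemma~\ref{carry}(ii) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{linear}]
By decreasing $\delta$ we may assume that $\ell$ is large in terms of $\eps$. Let $n=\lceil\log_2(6/\eps)\rceil$, let $J$ be least with $a_J\ge\ell^4$, and put $P=3(2J)^n$. Then $P^2\le\ell^{\eps/2}$. Define
\[x_i=\ell^{-2^{i-1}\eps},\qquad d_i=x_i\ell^{1+\eps}/P,\qquad M_i=P/x_i.\]
We have $Pd_i/M_i=d_{i+1}$ and $M_id_i=\ell^{1+\eps}$. Also $M_i\le\ell^4$ for $i<n$, and $d_n\le\ell^{-3}\ell^2\le1/10$.

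Start with $Q=0$ and the character given by Lemma~\ref{carry}(i). Then $\sum_{c\in\mathcal C^n}\Delta_Q(c)\le2\ell(2J)^n\le d_0$. Apply Proposition~\ref{round} $n$ times, with $(d,M)=(d_i,M_i)$ for $i=0,\dots,n-1$. We end with a character carried by $5^nA-5^nA$ and a variable $Q$ such that $\ent(Q)\le4n\ell^{1+\eps}$ and $\Delta_Q(1)\le1/10$. Lemma~\ref{finish} gives the theorem with $m=2\cdot5^n=O(\eps^{-3})$ and $D=\lceil64n\ell^{1+\eps}\rceil$.
\end{proof}

\section{Freiman-linear maps and almost-periodicity}\label{secFre}

Let $K$ be a finite abelian group. A set $X\subseteq H\times K$ is a \emph{graph} if its projection to $H$ is injective. For a map $L$ from a subset of $H$ to $K$ we write $\tilde y=(y,L(y))$. The next proof uses a standard separation argument; compare~\cite{GT}.

\begin{lemma}\label{lift}
Let $\Lambda\ge2$ and let $X\subseteq H\times K$ be a graph with $|X|\ge e^{-\Lambda}|H|$ and $|X-X|\le e^\Lambda|H|$. There are $\Psi\in\hat H^D$, where $D\lesssim\Lambda$ depends only on $\Lambda$ and $\eps$, and a Freiman-linear map $L\colon B(\Psi;1/(6D))\to K$ such that $\tilde y\in mX-mX$ for every $y$ in its domain.
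\end{lemma}
\begin{proof}
Let $Z=\{\zeta\in K:(0,\zeta)\in3mX-3mX\}$. As $X$ is a graph, $|X||Z|\le|(3m+1)X-3mX|$. The Pl\"unnecke--Ruzsa inequality~\cite[Chapter 6]{TV} then gives $|Z|\le e^{O(\Lambda)}$.

For $\zeta\ne0$, a random $\chi\in\hat K$ has $\|\chi(\zeta)\|\ge1/4$ with probability at least $1/3$. So we can choose $O(\Lambda)$ characters such that every non-zero $\zeta\in Z$ satisfies this for one of them. Split $\mathbb T$ into $13m$ equal arcs. Pass to a subset $X'\subseteq X$ of size at least $e^{-O(\Lambda)}|H|$ on which each chosen character stays within one arc. Then $3mX'-3mX'$ meets $\{0\}\times K$ only in $0$.

Apply Theorem~\ref{linear} to the projection of $X'$. Each $y$ in the resulting Bohr set lifts to an element $\tilde y\in mX'-mX'$. If $y_3=y_1-y_2$, then $\tilde y_1-\tilde y_2-\tilde y_3$ lies in $3mX'-3mX'$ and in $\{0\}\times K$, so it vanishes.
\end{proof}

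We quote the Croot--Sisask lemma~\cite{CS} in its $L^\infty$ form; see~\cite[Theorem 5.1]{SS}.

\begin{theorem}\label{cs}
Let $X_1,X_2,\Omega$ be non-empty subsets of a finite abelian group, with $|X_1-X_1|\le M|X_1|$ and $|\Omega|\le M|X_2|$ for some $M\ge2$. Let $F(y)=\Prob(a_1+a_2+y\in\Omega)$, where the $a_i\in X_i$ are uniform and independent. For every $\kappa\in(0,1)$ there is $T\subseteq X_1$ with $|T|\ge\exp(-O(\kappa^{-2}\log^2M))|X_1|$ such that $|F(y+t)-F(y)|\le\kappa$ for all $y$ and all $t\in T-T$.
\end{theorem}

\begin{corollary}\label{ap}
Fix $\kappa\in(0,1)$ and let $\Lambda\ge2$. Let $X_1,X_2,\Omega\subseteq H\times K$ be non-empty, with $X_1$ a graph. Suppose that $|X_1|,|X_2|\ge e^{-\Lambda}|H|$ and $|X_1-X_1|,|\Omega|\le e^\Lambda|H|$. There are $\Psi\in\hat H^D$, where $D\lesssim\Lambda^2$ depends only on $\Lambda,\kappa,\eps$, and a Freiman-linear map $L\colon B(\Psi;1/(6D))\to K$ such that for every $y$ in its domain
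\[\Prob(a_1+a_2+\tilde y\in\Omega)\ge\Prob(a_1+a_2\in\Omega)-\kappa.\]
\end{corollary}
\begin{proof}
Apply Theorem~\ref{cs} with accuracy $\kappa/m$. Then apply Lemma~\ref{lift} to $T$, with $O(\Lambda^2)$ in place of $\Lambda$. Each $\tilde y$ is a sum of $m$ elements of $T-T$.
\end{proof}

\noindent\textbf{Remark.} With $K$ trivial, $X_1=A$, $X_2=-A$ and $\Omega=A-A$, the corollary gives a Bohr set of codimension $D\lesssim\ell^2$ and radius $1/(6D)$ inside $2A-2A$.

\section{Linear structure in a family of Bohr sets}\label{secSel}

Let $Y\subseteq H$ have density $\alpha>0$, let $D\ge2$, and let $\gamma\colon Y\to\hat G^D$ be any map. This section studies the set
\begin{equation}\label{tildeA}
\tilde A=\big\{(x,z):z\in Y,\ x\in B(\gamma(z);1/(12D))\big\}.
\end{equation}
The passage to independent variables in the following proof is a form of dependent random choice, as in the sifting of Kelley and Meka~\cite{KM}.

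\begin{proposition}\label{select}
Fix $j\in\{1,2\}$, $\kappa\in(0,1/4]$ and $C\ge1$, and put $p=2^j$. There are an integer $k$ with $2\le k=O(D\log D)$, a number $\Lambda=O(k^2\log k+\log\alpha^{-1})$, graphs $X_1,\dots,X_p\subseteq H\times\hat G^k$ and a set $\Omega\subseteq H\times\hat G^k$ with the following properties.
\begin{itemize}
\item[\textbf{(i)}] $|X_l|\ge e^{-\Lambda}|H|$ for all $l$, and $|X_1-X_1|,|\Omega|\le e^\Lambda|H|$.
\item[\textbf{(ii)}] For independent uniform $a_l\in X_l$ we have $\Prob(a_1+\dots+a_p\in\Omega)\ge1-\kappa$.
\item[\textbf{(iii)}] If $(h,\beta)\in\Omega$, then $(\dver^j\tilde A)_{\bullet h}$ misses at most $k^{-Ck}|G|$ elements of $B(\beta;1/(4k))$.
\end{itemize}
\end{proposition}
\begin{proof}
For $\mathbf z\in Y^p$, let $h(\mathbf z)=z_1-z_2+\dots-z_p$, and let $\gamma(\mathbf z)\in\hat G^{N}$ be the concatenation of the $\gamma(z_l)$, where $N=pD$. Take $R$ and $q$ from Lemma~\ref{cover} with $\rho=1/(12D)$. By~\eqref{diss}, we can choose $k=O(D\log D)$ with $k\ge\max(2,\log q)$ that bounds the length of every dissociated sequence in $[-R,R]^N$. Put $\kappa'=\kappa/8$ and $\tau=\kappa'k^{-Ck}/(4q^3)$. Then $\log\tau^{-1}=O(k\log k)$.

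\medskip
\noindent\textbf{Selecting the frequencies.} Given a sequence $\lambda_1,\dots,\lambda_i$ in $[-R,R]^N$, put
\[w(\mathbf z)=\big(h(\mathbf z),\lambda_1\cdot\gamma(\mathbf z),\dots,\lambda_i\cdot\gamma(\mathbf z)\big),\]
and let $\mathcal E$ be the set of pairs $(\mathbf z,\mathbf z')$ with $w(\mathbf z)=w(\mathbf z')$. Begin with the empty sequence, for which $|\mathcal E|\ge\alpha^{2p}|H|^{2p-1}$. Suppose that some $\mu\in[-R,R]^N$ outside the current span satisfies $\mu\cdot\gamma(\mathbf z)=\mu\cdot\gamma(\mathbf z')$ for at least a proportion $\tau$ of $\mathcal E$. Then append $\mu$ and repeat. This stops after at most $k$ steps, and we pad the sequence with zeros to length $k$. At the end, $|\mathcal E|\ge\tau^k\alpha^{2p}|H|^{2p-1}$. Put $\theta=\kappa'\tau^k\alpha^{2p}$.

Let $\Omega$ consist of the values $\omega$ of $w$ that satisfy two conditions:
\begin{itemize}
\item $\omega$ has at least $\theta|H|^{p-1}$ preimages;
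\item for a uniform preimage $\mathbf z$ and every $\mu\in[-R,R]^N$ outside the span, $\mu\cdot\gamma(\mathbf z)$ has collision probability at most $q\tau/\kappa'$.
\end{itemize}
The first condition gives $|\Omega|\le|H|/\theta$. If $x\in B(\gamma(\mathbf z);1/(12D))$, then $(x,h(\mathbf z))\in\dver^j\tilde A$. So (iii) follows from the second condition and Lemma~\ref{cover}, with $E$ the span of $\beta$.

Now let $(\mathbf z,\mathbf z')$ be uniform in $\mathcal E$. The first condition fails for $w(\mathbf z)$ with probability at most $\theta|H|^{2p-1}/|\mathcal E|\le\kappa'$. By Markov's inequality and a union bound over $\mu$, the second also fails with probability at most $\kappa'$.

\medskip
\noindent\textbf{Making the summands independent.} We can write $w(\mathbf z)=\sum_lf_l(z_l)$, where $f_l(z)$ has first coordinate $\pm z$. Each $F_l=f_l(Y)$ is a graph. Condition on the differences $s_l=f_l(z_l)-f_l(z_l')$, which sum to zero. The elements $a_l=f_l(z_l)$ then become independent and uniform on the sets $X_l=F_l\cap(F_l+s_l)$.

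Since $\sum_s|F_l\cap(F_l+s)|\le|H|^2$ and any $p-1$ of the $s_l$ determine the last, at most $\theta|H|^{2p-1}$ pairs in $\mathcal E$ have $|X_l|<\theta|H|$, for each $l$. So all the $X_l$ have size at least $\theta|H|$ with probability at least $1-p\kappa'\ge1/2$. We may therefore fix $(s_l)$ so that this holds and $\Prob(\sum a_l\notin\Omega)\le4\kappa'$.

Keep only those $a_1\in X_1$ for which the conditional probability of $\sum a_l\notin\Omega$ is at most $\kappa$. At least half of $X_1$ remains, and (ii) holds. For $a,a'\in X_1$, at least half of all $(a_2,\dots,a_p)$ complete both $a$ and $a'$ to elements of $\Omega$. So $a-a'$ has at least $|X_2|/2$ representations as a difference of two elements of $\Omega$. Hence $|X_1-X_1|\le2|\Omega|^2/|X_2|\le2\theta^{-3}|H|$, which proves (i).
\end{proof}

\section{The bilinear Bogolyubov argument}\label{secMain}

In both proofs, $Y_0$ is the set of $z\in H$ with $|A_{\bullet z}|\ge\delta|G|/2$. It has density at least $\delta/2$.

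\subsection{Four operations}

We twice use the following union bound over sets of indices.
\begin{equation}\label{tail}
\parbox{0.85\textwidth}{If $s$ independent events each have probability at most $4^{-n}$, then the probability that at least $s/n$ of them occur is at most $2^s4^{-s}=2^{-s}$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{four}]
Fix $n$.

\medskip
\noindent\textbf{Step 1.} For $z\in Y_0$, put $S_z=A_{\bullet z}-A_{\bullet z}$, and let $\nu_z$ be the law of the difference of two independent uniform elements of $A_{\bullet z}$. Corollary~\ref{ap}, with trivial $K$, gives $D\lesssim\ell^2$ and $\gamma(z)\in\hat G^D$ such that
\[\Prob_{u\sim\nu_z}(u+t\notin S_z)\le4^{-2n}\qquad\text{for all }t\in B(\gamma(z);1/(6D)).\]
Choose $s=O(D\log D)$ with $4n2^{-s}<(12D)^{-2nD}$. Given $\mathbf u\in G^s$, call $t\in B(\gamma(z);1/(6D))$ \emph{bad for $z$} if $u_j+t\notin S_z$ for at least $s/(2n)$ indices $j$. Say that $\mathbf u$ \emph{serves} $z$ if at most $2^{1-s}|G|$ elements are bad for $z$.

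By~\eqref{tail} and Markov's inequality, a tuple drawn from $\nu_z^{\otimes s}$ serves $z$ with probability at least $1/2$. Since $\nu_z\le2/(\delta|G|)$ pointwise, a uniform tuple serves $z$ with probability at least $\frac12(\delta/2)^s$. So a single tuple $\mathbf u$ serves all $z$ in a set $Y\subseteq Y_0$ of density $\alpha\ge\frac12(\delta/2)^{s+1}$. Define $\tilde A$ by~\eqref{tildeA}.

\begin{claim}\label{shift}
Any $2n$ points $(t_i,z_i)\in\tilde A$ can be moved into $\dhor A$ by a common horizontal translation.
\end{claim}
\begin{proof}
By~\eqref{size}, the intersection of the sets $B(\gamma(z_i);1/(12D))$ has size at least $(12D)^{-2nD}|G|$. So it contains some $t$ such that, for every $i$, the element $t+t_i$ is not bad for $z_i$. Each $i$ then rules out fewer than $s/(2n)$ indices $j$. For a remaining $j$ we have $u_j+t+t_i\in S_{z_i}$ for all $i$.
\end{proof}

\noindent\textbf{Step 2.} Apply Proposition~\ref{select} with $j=1$, $\kappa=4^{-n}/2$ and $C=5n+1$. We get $k\lesssim\ell^2$ and $\Lambda\lesssim\ell^4$. Corollary~\ref{ap} then gives $\Psi\in\hat H^{D'}$ with $D'\lesssim\ell^8$, and a Freiman-linear map $L=(L_1,\dots,L_k)\colon B(\Psi;\sigma)\to\hat G^k$ with $\sigma=1/(6D')$, such that
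\begin{equation}\label{most}
\Prob(a_1+a_2+\tilde y\notin\Omega)\le4^{-n}\qquad\text{for all }y\in B(\Psi;\sigma).
\end{equation}

\noindent\textbf{Step 3.} Put $\sigma'=\sigma/(8D')$. By~\eqref{size} and the pigeonhole principle, there is $\sigma_1$ with $\sigma/4\le\sigma_1\le\sigma/2-\sigma'$ such that $B_1=B(\Psi;\sigma_1)$ and $B_2=B(\Psi;\sigma_1+\sigma')$ satisfy $|B_2|\le2|B_1|$.

Put $\theta=1/(24k)$ and choose $s'=O(k\log k)$ with $2n2^{-s'}<\theta^{nk}$. Let $w_1,\dots,w_{s'}$ be independent samples of $a_1+a_2$. Call $y\in B(\Psi;\sigma)$ \emph{bad} if $w_j+\tilde y\notin\Omega$ for at least $s'/n$ indices $j$. By~\eqref{tail} and~\eqref{most}, we can fix the samples so that $v-v'$ is bad for at most a proportion $2^{-s'}$ of the pairs $(v,v')\in B_2\times B_1$.

Let $\Gamma$ consist of all the $\hat G$-coordinates of $w_1,\dots,w_{s'}$, so that $|\Gamma|\le ks'\lesssim\ell^4$. Define $W$ by~\eqref{variety}, with $r=k$ and $\rho=\min(\theta,\sigma')$. These parameters satisfy the required bounds.

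Let $(x_1,y_1),\dots,(x_n,y_n)\in W$, and let $v,v'\in B_1$ be uniform and independent. Split $\mathbb T$ into $24k$ equal arcs. By Cauchy--Schwarz, with probability at least $\theta^{nk}$ the values $L_l(v)(x_i)$ and $L_l(v')(x_i)$ lie in the same arc for all $i$ and $l$. On the other hand, $v+y_i\in B_2$, so $v+y_i-v'$ is bad with probability at most $2^{1-s'}$. Hence there is $y'=v-v'$ such that no $y'+y_i$ is bad and $x_i\in B(L(y');\theta)$ for all $i$.

Since no $y'+y_i$ is bad and $L$ is Freiman-linear, some index $j$ has $w_j+\tilde y'+\tilde y_i\in\Omega$ for all $i$. Write this element as $(h+y_i,\beta^{(i)})$, where $h$ does not depend on $i$. Each coordinate of $\beta^{(i)}$ is the sum of an element of $\Gamma$, a coordinate of $L(y')$ and a coordinate of $L(y_i)$. Therefore $x_i\in B(\beta^{(i)};1/(8k))$.

The intersection of these $n$ Bohr sets has size at least $(8k)^{-nk}|G|>nk^{-Ck}|G|$. By Proposition~\ref{select}(iii), it contains an element $x'$ with $(x'+x_i,h+y_i)\in\dver\tilde A$ for all $i$. These $n$ memberships are witnessed by $2n$ points of $\tilde A$. Claim~\ref{shift} moves those points into $\dhor A$ by some $(u,0)$. Then $(u+x'+x_i,h+y_i)\in\dver\dhor A$ for all $i$.
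\end{proof}

\subsection{Longer words}

Here we avoid Theorem~\ref{cs}, which would square the exponent. Lemma~\ref{lift} gives only one representation of each $\tilde y$, so we have to make that representation random.

\begin{proof}[Proof of Theorem~\ref{long}]
Let $b$ be least with $2^{b-1}\ge m$. Applying an operation $b$ times replaces each row or column $S$ by a set containing $mS-mS$.

\medskip
\noindent\textbf{Step 1.} By Theorem~\ref{linear}, $\dhor^bA$ contains a set $\tilde A$ of the form~\eqref{tildeA}, with $Y=Y_0$ and $D\lesssim\ell$.

\medskip
\noindent\textbf{Step 2.} Apply Proposition~\ref{select} with $j=2$, $\kappa=1/(16m)$ and $C=5$. We get $k\lesssim\ell$ and $\Lambda\lesssim\ell^2$. Put $A'=\dhor\dver^2\tilde A$. By Lemma~\ref{fill},
\begin{equation}\label{rows}
A'_{\bullet h}\supseteq B(\beta;1/(8k))\qquad\text{for all }(h,\beta)\in\Omega.
\end{equation}
Fix a suitable $a_4\in X_4$ and replace $X_3$ by $X_3+a_4$, so that $\Prob(a_1+a_2+a_3\notin\Omega)\le\kappa$.

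\medskip
\noindent\textbf{Regularization.} Take $R$ and $q$ from Lemma~\ref{cover} with $N=2mk$ and radius $1/(8k)$. Let $s=O(k\log k)$ bound the length of every dissociated sequence in $[-2R,2R]^k$. Put
\[\rho_0=\frac1{4(kR+6m^2s)},\qquad\tau=\frac{(\rho_0/2)^{k+4s}}{32q^2},\]
so that $\log\tau^{-1}\lesssim\ell$. For $\nu\in\mathbb Z^k$ and $w=(h,\beta)$, write $\nu\cdot w=\nu\cdot\beta$.

Call a set $Z\subseteq H\times\hat G^k$ \emph{regular} if there is a dissociated sequence $\mathcal N$ in $[-2R,2R]^k$ with two properties. First, $\nu\cdot w$ is constant on $Z$ for each $\nu\in\mathcal N$. Second, for each $\nu\in[-2R,2R]^k$ outside the span of $\mathcal N$, every level set of $\nu\cdot w$ in $Z$ has size at most $\tau|Z|$. Every non-empty set has a regular subset of relative size at least $\tau^s$: while the second property fails, pass to the offending level set and append $\nu$.

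By removing regular subsets repeatedly, we partition all but a proportion $\kappa$ of $X_2$ into regular sets of size at least $\kappa\tau^s|X_2|$. We do the same for $X_3$. By averaging, there are parts $Z_2$ and $Z_3$, with sequences $\mathcal N_2$ and $\mathcal N_3$, such that $\Prob(a+v+v'\notin\Omega)\le2\kappa$ for uniform $(a,v,v')\in X_1\times Z_2\times Z_3$. So at least half of the elements $a\in X_1$ satisfy
\begin{equation}\label{each}
\Prob_{v\in Z_2,\,v'\in Z_3}(a+v+v'\notin\Omega)\le4\kappa=1/(4m).
\end{equation}

On these elements the tuple $(\nu\cdot a)_{\nu\in\mathcal N_2}$ takes at most $2|\Omega|/|Z_2|$ values. To see this, choose one $a$ for each value. For some $v'$, at least half of the resulting sums $a+v+v'$ with $v\in Z_2$ lie in $\Omega$. These sums are distinct, because the tuple is constant on $Z_2$. The same argument applies to $\mathcal N_3$.

We obtain a set $Z_1\subseteq X_1$ with $\log(2|H|/|Z_1|)\lesssim\ell^2$, on which~\eqref{each} holds and $\nu\cdot a$ is constant for every $\nu\in\mathcal N_2\cup\mathcal N_3$. Let $\Gamma$ consist of these constants, together with the constant values of $\mathcal N_2$ on $Z_2$ and of $\mathcal N_3$ on $Z_3$. Then $|\Gamma|\le4s\lesssim\ell$.

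\medskip
\noindent\textbf{Step 3.} Lemma~\ref{lift}, applied to $Z_1$, gives $\Psi\in\hat H^{D'}$ with $D'\lesssim\ell^2$, and a Freiman-linear map $L\colon B(\Psi;1/(6D'))\to\hat G^k$. Fix $y$ in its domain and write
\[\tilde y=a_1-a_2+\dots+a_{2m-1}-a_{2m},\qquad a_i\in Z_1.\]
Choose $v_1,\dots,v_m\in Z_2$ and $v_1',\dots,v_m'\in Z_3$ uniformly and independently. With $v'_{m+1}=v'_1$, put
\[w_{2i-1}=a_{2i-1}+v_i+v_i',\qquad w_{2i}=a_{2i}+v_i+v'_{i+1}.\]
The alternating sum of the $w_i$ is $\tilde y$. By~\eqref{each}, all the $w_i$ lie in $\Omega$ with probability at least $1/2$.

Let $\mu_1,\dots,\mu_{2m}\in[-R,R]^k$ and put $\mu_0=\mu_{2m}$. Then
\begin{align*}
\sum_{i\le2m}(-1)^{i+1}\mu_i\cdot w_i={}&\mu_1\cdot L(y)+\sum_{i\le2m}(-1)^{i+1}(\mu_i-\mu_1)\cdot a_i\\
&+\sum_{i\le m}(\mu_{2i-1}-\mu_{2i})\cdot v_i+\sum_{i\le m}(\mu_{2i-1}-\mu_{2i-2})\cdot v_i'.
\end{align*}
There are two cases.
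\begin{itemize}
\item Suppose that every $\mu_{2i-1}-\mu_{2i}$ lies in the span of $\mathcal N_2$ and every $\mu_{2i-1}-\mu_{2i-2}$ lies in the span of $\mathcal N_3$. Then each $\mu_i-\mu_1$ is a sum of at most $2m$ elements of these spans. So the character above belongs to the set $E$ of signed sums of at most $kR+6m^2s$ characters taken from $\Gamma$ and $L(y)$.
\item Otherwise, regularity and independence show that it takes each value with probability at most $\tau$. After conditioning on all the $w_i$ lying in $\Omega$, the bound becomes $2\tau$.
\end{itemize}

Apply Lemma~\ref{cover} to the concatenation of the $\hat G^k$-coordinates of the $w_i$, under this conditioning. Note that $B(E;1/4)\supseteq B(\Gamma\cup L(y);\rho_0)$. For all but $8q^2\tau|G|$ elements $x$ of the latter set, we find $w_i=(h_i,\beta_i)\in\Omega$ with alternating sum $\tilde y$ and with $x\in B(\beta_i;1/(8k))$ for all $i$. By~\eqref{rows}, each $(x,h_i)$ lies in $A'$, so $(x,y)\in\dver^bA'$.

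By Lemma~\ref{fill} and the choice of $\tau$, the row of $\dhor\dver^bA'$ indexed by $y$ contains $B(\Gamma\cup L(y);\rho_0/2)$. This proves the theorem, with $r=k$ and $\rho=\min(\rho_0/2,1/(6D'))$.
\end{proof}

\appendix
\section{Words and examples}\label{app}

\begin{proof}[Proof of Corollary~\ref{words}]
Once $\dhor$ has been applied, every non-empty row contains $0$, and both operations preserve this property. So later applications of $\dhor$ can only enlarge the set. The same holds for $\dver$.

Let $w$ be as in the first assertion, and suppose that $\dhor$ is applied first. By deleting letters other than the first application of each operation, we can reduce $w$ to $\dver\dhor\dver\dhor$ or $\dhor\dver\dver\dhor$. Theorem~\ref{four} then applies.

If $\dver$ is applied first, the same argument gives a variety $W^{\mathsf T}(\rho)$ in which $G$ and $H$ have exchanged roles. Both operations map $W^{\mathsf T}(\rho')$ into $W^{\mathsf T}(2\rho')$ for $\rho'\le\rho/2$. By~\eqref{size}, $W^{\mathsf T}(\rho/16)$ has density at least $\exp(-\ell^{O(1)})$. Applying Theorem~\ref{four} to it gives a variety of the form~\eqref{variety} inside $W^{\mathsf T}(\rho)$.

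For the second assertion we work over $\mathbb F_2$. There a variety contains all $(x,y)\in\Gamma^\perp\times\Psi^\perp$ with $L_i(y)(x)=0$ for every $i$, and the $L_i$ are linear on $\Psi^\perp$. We use the fact that a subspace of codimension $d$ contains a vector with at most $d$ zero coordinates.

Suppose that $w$ uses $\dhor$ at most once. Let $S\subseteq\mathbb F_2^n$ be Ruzsa's niveau set~\cite{Ruz} of vectors of weight less than $n/2-\sqrt n$, whose density is bounded below. For $A=S\times S$ we have $wA\subseteq(S-S)\times\mathbb F_2^n$. Every element of $S-S$ has more than $2\sqrt n$ zeros, so $|\Gamma|>2\sqrt n$. The case where $w$ uses $\dver$ at most once is the same, with $\Psi$ in place of $\Gamma$.

Suppose that $w=\dver^a\dhor^b$. Let $H=\mathbb F_2^n$, $G=\mathbb F_2^H$ and $A=\{(x,y):x(y)=0\}$. Then $\delta=1/2$ and $\dhor A=A$. Choose $x\in\Gamma^\perp$ with at most $|\Gamma|$ zeros. The column of $wA$ at $x$ has at most $|\Gamma|^{2^a}$ elements, while that of the variety has at least $2^{n-|\Psi|-r}$. So $r+|\Gamma|+|\Psi|$ tends to infinity with $n$. The transposed example deals with $\dhor^a\dver^b$.
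\end{proof}

Finally, we check the lower bounds mentioned in the introduction. Both of the following sets are fixed by $\dhor$ and $\dver$, and have density at least $2^{-d}$.

If $U\le\mathbb F_2^n$ has codimension $d$, then any variety inside $U\times H$ has $|\Gamma|\ge d$.

Next, let $A=\{(x,y)\in\mathbb F_{2^d}^n\times\mathbb F_{2^d}^n:x\cdot y=0\}$. If $|\Gamma|$ and $|\Psi|$ stay bounded as $n\to\infty$, then $A$ has density $2^{-d}+o(1)$ in $\Gamma^\perp\times\Psi^\perp$. A variety has density at least $2^{-r}$ there, so any variety inside $A$ has $r\ge d$.

\end{document}
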